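\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\Ham}{\overline{\operatorname{Ham}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\lk}{\mathrm{lk}}

\title[Linking numbers and actions of lattices]{Linking numbers of area-preserving homeomorphisms and actions of lattices on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We regularise the average asymptotic linking number between the orbits
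of an area-preserving surface homeomorphism and a pair of fixed points.
The result is a quasimorphism of arbitrarily small defect. We use it to
prove that nontrivial Hamiltonian homeomorphisms are undistorted in
genus at least two, undistorted on the sphere if they have three fixed
points, and at most quadratically distorted on the torus. It follows that
every action of a non-uniform irreducible lattice of higher rank by
area-preserving homeomorphisms of a compact surface factors through a
finite group.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

Zimmer~\cite{Z} conjectured that a lattice of higher rank can act on a
closed manifold of small dimension, preserving a volume form, only
through a finite group. A basic case is that of a subgroup of finite
index in $\SL_3(\Z)$ acting on a surface. For diffeomorphisms this case
was settled by Polterovich~\cite{P} in genus at least two, and by Franks
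and Handel~\cite{FH1,FH2} in general. Brown, Fisher and
Hurtado~\cite{BFH1,BFH2} have since proved the differentiable conjecture
in great generality; see~\cite{BDZ} for class $C^1$. All these proofs use
derivatives. For homeomorphisms, actions on the circle are
understood~\cite{Wi,DH}, and groups with enough torsion, such as
$\SL_n(\Z)$ itself, can be treated by Smith theory~\cite{BV}. As far as
we know, the conjecture has remained open for torsion-free lattices
acting on surfaces by area-preserving homeomorphisms. In this paper we
prove it for all non-uniform irreducible lattices of higher rank and all
compact surfaces.

Polterovich's argument compares the symplectic actions of two fixed
points $y$ and $w$. Their difference is a linking number. Extending
Arnold's work~\cite{A}, Kotschick and Vogel~\cite{KV} closed up long flow
lines by short paths, linked them with a null-homologous cycle of
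codimension two, and showed that the average is a Hopf-type integral. On
a surface the cycle is $w-y$, and the integral is the flux through an arc
from $y$ to $w$, that is, the difference of the actions;
compare~\cite{GG}. For a homeomorphism the linking numbers need not be
integrable. Wang~\cite{W} defined the action under a boundedness
hypothesis on them. The application to groups meets a further
difficulty: a bound is needed for each generator that is uniform over
all pairs of points, and a homeomorphism can twist without bound on
smaller and smaller discs.

We regularise this linking number. In a step resembling the use of short
paths in~\cite{KV}, flow lines are closed up along the boundary of a disc of small area
$\eta$ containing $y$ and $w$, and Floer theory selects the ones to be
averaged. This is done in section~\ref{s:link}. The resulting number
$\Lambda_\eta$ is defined for homeomorphisms, ignores twisting on discs
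of area less than $\eta$, and is additive up to an error of $4\eta$. It
is built from the quasimorphism of Entov and Polterovich~\cite{EP}.
Continuous quasimorphisms of small defect, averaging over the whole
surface, were found in~\cite{CHMSS}. Ours are localised at fixed points,
and this lets them detect individual homeomorphisms: in
section~\ref{s:leaves} we show that $\Lambda_\eta$ stays away from zero
as $\eta\to0$ whenever $y$ and $w$ are joined by a leaf of one of Le
Calvez's transverse foliations~\cite{L1}.

In section~\ref{s:dist} we deduce that, in any finitely generated group
of Hamiltonian homeomorphisms of a closed surface, the word length of
$f^n$ grows linearly for every $f\neq\Id$. There are two qualifications:
on the sphere $f$ must have three fixed points, and on the torus the
lower bound is of order $\sqrt n$ (Theorems~\ref{t:sphere}
and~\ref{t:genus}). Preservation of area is essential here, since every
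homeomorphism of the sphere is distorted in some group of
homeomorphisms~\cite{CF}. The application to lattices is
Theorem~\ref{t:zimmer} in section~\ref{s:lattices}. The appendix contains
the estimate from Floer theory responsible for the small defect.

\section{Preliminaries}\label{s:prelim}

Unless stated otherwise, surfaces are connected and oriented and carry an
area form $\omega$, and homeomorphisms preserve orientation and area.
Isotopies of homeomorphisms need not preserve area.

For a closed surface $S$ we write $\Ham(S)$ for the group of Hamiltonian
homeomorphisms. It is the kernel of the mass flow homomorphism, which
maps the homeomorphisms isotopic to the identity to an abelian group. For
the sphere it contains all homeomorphisms. By Fathi's fragmentation
theorem~\cite{Fa}, given an open cover of $S$ by discs, every element of
$\Ham(S)$ is a product of homeomorphisms each supported in one of the
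discs. We also use that every homeomorphism is a uniform limit of
area-preserving diffeomorphisms~\cite{Oh}.

A function $q$ on a group is a homogeneous quasimorphism of defect at
most $d$ if $q(f^k)=kq(f)$ for $k\in\Z$ and $|q(fg)-q(f)-q(g)|\le d$. Such
a function is a homomorphism on every solvable subgroup. The next lemma
is well known, see~\cite{EPP}.

\begin{lem}\label{l:extend}
If a homogeneous quasimorphism $q$ on a dense subgroup of a topological
group is bounded near the identity, then it extends to a continuous
homogeneous quasimorphism with the same defect.
\end{lem}
\begin{proof}
Suppose $|q|\le C$ near the identity. Given $f$ and $k$, any two elements
$\phi,\psi$ of the subgroup close enough to $f$ satisfy
$k|q(\phi)-q(\psi)|\le|q(\phi^{-k}\psi^k)|+d\le C+d$. So $q(\phi)$
converges as $\phi\to f$, and the limit has the stated properties.
\end{proof}

Consider a sphere of area $2A$ and an \emph{equator} $L$, meaning a smooth
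embedded circle that bisects the area. A \emph{chord} of a Hamiltonian
$H\colon[0,1]\times S^2\to\R$ is a flow line $\gamma\colon[0,1]\to S^2$
with both ends on $L$. A \emph{capping} is a half-disc $u$ bounded by
$\gamma$ and a path in $L$, and the action of the capped chord is
$\int H_t(\gamma(t))\,dt-\int u^*\omega$. Lagrangian Floer homology over
$\F_2$ assigns to $H$ spectral invariants $\ell_+(H)$ and $\ell_-(H)$,
belonging to the fundamental class and the point class of $L$. Write
$H\#K$ and $\bar H$ for the Hamiltonians generating the composed and the
inverse flow. The following properties are proved in~\cite{LZ}.
\begin{enumerate}
\item[(S1)] If the time-one image of $L$ is transverse to $L$, then
$\ell_\pm(H)$ are actions of capped chords.
\item[(S2)] The $\ell_\pm$ are continuous for the uniform norm and natural
under area-preserving diffeomorphisms. They depend only on
$\iint H\omega\,dt$ and on the homotopy class, with fixed ends, of the flow
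of $H$.
\item[(S3)] $\ell_+(H\#K)\le\ell_+(H)+\ell_+(K)$ and
$\ell_+(\bar H)=-\ell_-(H)$.
\item[(S4)] If each $H_t$ is constant on $L$, then
$\ell_\pm(H)=\int H_t|_L\,dt$.
\end{enumerate}
It follows that $\ell_-$ is superadditive, that the limit
$\mu(H)=\lim\frac1k\ell_+(H^{\#k})$ exists, and that
\begin{equation}\label{e:between}
\ell_-(H)\le\mu(H)\le\ell_+(H)\ .
\end{equation}
All equators are Hamiltonian isotopic, so by (S2) and (S3) the number
$\mu(H)$ does not depend on $L$. Up to normalisation it is the
quasimorphism of~\cite{EP}. In the appendix we prove:

\begin{prop}\label{p:norm}
If each $H_t$ is constant on a fixed open disc $B$ disjoint from $L$, then
$\ell_+(H)-\ell_-(H)\le A-\area(B)$.
\end{prop}

Finally we need transverse foliations. We state the theorem of Le Calvez,
in the form completed by B\'eguin, Crovisier and Le Roux, for the sphere.

\begin{thm}[\cite{L1,BCL}]\label{t:foliation}
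Let $I$ be an isotopy from the identity to a homeomorphism $f$ of a sphere
$\Sigma$, fixing a finite set $P$ pointwise. Then $I$ is homotopic,
relative to $P$ and with fixed ends, to an isotopy with the following
property. If $K\supset P$ is the set of points that it fixes at all times,
then $\Sigma\setminus K$ has an oriented topological foliation such that
the trajectory of each point of $\Sigma\setminus K$ is homotopic in
$\Sigma\setminus K$, with fixed ends, to a path positively transverse to
the leaves.
\end{thm}

We call such an isotopy \emph{maximal}. A positively transverse loop
$\Gamma$ can be put in general position. Its winding number function
$n_\Gamma$, defined up to a constant on $\Sigma\setminus\Gamma$, then takes
finitely many values, and jumps up whenever a leaf crosses $\Gamma$ (for
the appropriate orientation convention); see~\cite{LT}. The following
consequence is standard.

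\begin{lem}\label{l:limit}
The $\alpha$- and $\omega$-limit sets of each leaf are disjoint compact
connected subsets of $K$.
\end{lem}
\begin{proof}
Write $a\to b$ if a positively transverse path runs from $a$ to $b$. This
relation is open and transitive, and $z\to f(z)$ for all $z\notin K$.
Given $p\notin K$, choose a recurrent point $z$ close to $p$, with $f^n(z)$
also close to $p$ and $n\ge3$. Then $p\to f(z)\to f^{n-1}(z)\to p$, so a
positively transverse loop $\Gamma$ passes through $p$. As $n_\Gamma$ is
bounded, a leaf can cross $\Gamma$ only finitely often. Hence no leaf is
closed or accumulates at $p$. The function $n_\Gamma$ takes different
values on the two limit sets of the leaf through $p$.
\end{proof}

\section{Linking numbers between homeomorphisms and pairs of fixed points}\label{s:link}

Let $\Sigma$ be a sphere of area $V$. Fix $0<\eta<V/10$ and put
$c=V-2\eta$. For a finite set $P\subset\Sigma$ let $\HH(P)$ consist of the
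Hamiltonians for which all $H_t$ are locally constant on a common
neighbourhood of $P$.

A \emph{weight} is a measure $m=\sum_{p\in P}m_p\delta_p$ with $m_p\ge0$ and
$\sum m_p=c$. Given $H\in\HH(P)$, we form a new area form $\omega_m$ by
adding to $\omega$ a bump of total mass $m_p$ in a small disc about each
$p$, on which $H$ is constant. This does not change the flow of $H$. Let
$\mu_m(H)$ be the invariant $\mu(H)$ computed with $\omega_m$. By Moser's
theorem it does not depend on the bumps. An \emph{$m$-equator} is a circle
disjoint from $P$ that bisects $\omega+m$; each side then has mass
$V-\eta$. Put
$$
e(m)=V-\eta-\max_p m_p\ .
$$
Applying Proposition~\ref{p:norm} to the largest bump gives
$\ell_+-\ell_-\le e(m)$. Together with (S3) and~\eqref{e:between} this
shows, for every $m$-equator, that
\begin{equation}\label{e:defect}
\begin{gathered}
\ell_+(H)-e(m)\le\mu_m(H)\le\ell_+(H)\ ,\\
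|\mu_m(H\#K)-\mu_m(H)-\mu_m(K)|\le2e(m)\ .
\end{gathered}
\end{equation}

A difference $\mu_{m'}(H)-\mu_m(H)$ depends only on the time-one map of
$H$. Indeed, it is unchanged by adding a function of time to $H$, so we may
assume that $H$ vanishes near one point of $P$. The identity component of
the group of compactly supported area-preserving diffeomorphisms of
$\Sigma\setminus P$ is contractible, and $\iint H\omega_m\,dt$ is constant
along homotopies in this group. Now (S2) applies.

Fix two points $y,w$. A loop in $\Sigma\setminus\{y,w\}$ bounds a $2$-chain,
and we define its linking number $\lk$ with $w-y$ as the multiplicity of
the chain at $y$ minus the multiplicity at $w$. Let $T$ be the deck
transformation of the universal cover of $\Sigma\setminus\{y,w\}$
corresponding to $\lk=1$. Let $\GG(y,w)$ be the group of all lifts to this
cover of homeomorphisms of $\Sigma$ fixing $y$ and $w$, with the
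compact-open topology. A circle $L$ having $y$ and $w$ on the same side
lifts to a circle $\tilde L$. For $\tilde f\in\GG(y,w)$ we set
$$
I(\tilde f,L)=\{j\in\Z\mid\tilde f(\tilde L)\cap T^j\tilde L\neq\emptyset\}\ .
$$
This set is finite, and can only shrink under small perturbations of
$\tilde f$. If $\tilde f$ is the lift given by a Hamiltonian flow, then
$I(\tilde f,L)$ consists of the linking numbers of the chords, closed up by
paths in $L$. The choice of these short paths is irrelevant, because $L$
itself has linking number zero.

\begin{lem}\label{l:link}
Let $y,w\in P$, and let $m,m'$ be weights with
$m'-m=\beta(\delta_w-\delta_y)$, $\beta>0$, and $e(m),e(m')\le e$. Let $L$
be an $m$-equator with $y$ and $w$ on the same side. If $\tilde\phi$ is the
lifted time-one map of $H\in\HH(P)$, then
$$
\beta\min I(\tilde\phi,L)-e\ \le\ \mu_{m'}(H)-\mu_m(H)\ \le\
\beta\max I(\tilde\phi,L)+e\ .
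$$
\end{lem}
\begin{proof}
After a small perturbation of $H$ we may assume that $\phi(L)$ is
transverse to $L$, so that there are finitely many chords. The circle $L$
is an equator for each of the weights $m_\tau=m+\tau(\delta_w-\delta_y)$,
$0\le\tau\le\beta$. Let $\ell(\tau)$ be the corresponding invariant
$\ell_+(H)$. Moser's theorem identifies the forms $\omega_{m_\tau}$ by a
continuous family of diffeomorphisms preserving $L$, so $\ell$ is
continuous by (S2).

The action of a capped chord is an affine function of $\tau$, whose slope
is the linking number of the closed-up chord. Changing the capping adds a
multiple of $V-\eta$. By (S1) the graph of $\ell$ lies in this locally
finite family of lines. So $\ell$ is piecewise affine with slopes in
$I(\tilde\phi,L)$. Integrate over $\tau$ and use~\eqref{e:defect}.
\end{proof}

The \emph{regularised linking number} of $H\in\HH(\{y,w\})$ is
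$$
\Lambda_\eta(H)=\mu_{c\delta_w}(H)-\mu_{c\delta_y}(H)\ .
$$
For a third point $x$ and $H\in\HH(\{x,y,w\})$ we also need the variant
$$
\Lambda'_\eta(H)=\mu_{(c-\eta)\delta_x+\eta\delta_w}(H)-
\mu_{(c-\eta)\delta_x+\eta\delta_y}(H)\ .
$$
The weights have $e=\eta$ in the first formula, and $e=2\eta$ in the
second.

Let $G(x,y,w)$ be the group of homeomorphisms fixing the three points.
Each element $f$ has a preferred lift to $\GG(y,w)$, namely the one fixing
the points above $x$. We use this lift to define $I(f,L)$ and
$\Lambda_\eta(f;y,w)$.

\begin{prop}\label{p:Lambda}
\begin{enumerate}
\item $\Lambda_\eta$ extends to a continuous homogeneous quasimorphism
$\Lambda_\eta(\,\cdot\,;y,w)$ on $\GG(y,w)$ of defect at most $4\eta$. If
$D$ is a smooth closed disc of area $\eta$ with $y$ and $w$ in its
interior, then
$$
c\min I(\tilde f,\partial D)-\eta\le\Lambda_\eta(\tilde f)\le
c\max I(\tilde f,\partial D)+\eta\ .
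$$
If $\tilde f$ maps a lift of $\partial D$ onto its translate by $T^j$, then
$\Lambda_\eta(\tilde f)=cj$. In particular $\Lambda_\eta(T)=c$.
\item For $f\in G(x,y,w)$ we have
$\Lambda_\eta(f;y,w)=\Lambda_\eta(f;x,w)-\Lambda_\eta(f;x,y)$.
\item $\Lambda'_\eta$ extends to a continuous homogeneous quasimorphism on
$G(x,y,w)$. For each $f$ we have $\Lambda'_\eta(f)/\eta\to0$ as $\eta\to0$.
\item The quasimorphism $Q_\eta=\Lambda_\eta/c-\Lambda'_\eta/\eta$ vanishes
on every element of $G(x,y,w)$ that preserves a smooth closed disc of area
$\eta$ with $x$, $y$ and $w$ in its interior.
\end{enumerate}
\end{prop}
\begin{proof}
The lifted time-one maps of $\HH(\{y,w\})$ are dense in $\GG(y,w)$. To see
this, approximate a homeomorphism by a diffeomorphism and correct it near
$y$ and $w$ to be the identity there. Then compose with Dehn twists
supported very near these points, to make the chosen lift the identity
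near both ends. The result is isotopic to the identity with compact
support, and is therefore generated by an element of $\HH(\{y,w\})$. In the
same way $\HH(\{x,y,w\})$ generates a dense subgroup of $G(x,y,w)$, because
the mapping class group of a pair of pants is generated by the boundary
twists.

The boundary of a disc $D$ as in (1) is an equator for $c\delta_y$. Near the
identity we have $I(\,\cdot\,,\partial D)\subset\{0\}$, so $\Lambda_\eta$ is
bounded there by Lemma~\ref{l:link}. It extends by Lemma~\ref{l:extend}, and
the inequalities of Lemma~\ref{l:link} pass to the limit. Applying them to
the powers of $\tilde f$ gives the remaining claim in (1). Part (2) is
clear for Hamiltonians and follows in general by continuity.

A disc of area $\eta$ containing all three points is bounded by an equator
for the weights defining $\Lambda'_\eta$. So the same argument extends
$\Lambda'_\eta$, and Lemma~\ref{l:link} remains valid for the extension. If
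$f$ preserves such a disc, it maps a lift of the boundary onto some
translate by $T^j$. Then $\Lambda_\eta(f)=cj$ and $\Lambda'_\eta(f)=\eta j$,
which proves (4).

The boundary $L$ of a round disc of area $2\eta$ about $x$ is another
equator for these weights. Given $f$ and $k$, we have
$I(f^k,L)\subset\{0\}$ once $\eta$ is small, since the preferred lift fixes
the points above $x$. Then $k|\Lambda'_\eta(f)|\le2\eta$. This completes
the proof of (3).
\end{proof}

\begin{ex}\label{ex:flux}
Suppose that $H$ is constant on discs of area $\eta$ about $y$ and about
$w$. Applying (S4) to their boundaries we find
$$
\Lambda_\eta(H)=\int_0^1\big(H_t(w)-H_t(y)\big)\,dt\ .
$$
This is the flux through an arc joining the two points, the Hopf-type
integral which computes the average asymptotic linking number of the flow
lines with $w-y$. By contrast, if $H$ is supported in a disc of area less
than $\eta$, then $\Lambda_\eta(H)=0$ by Proposition~\ref{p:Lambda}(1),
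however large the flux may be.
\end{ex}

\section{Linking numbers between homeomorphisms and transverse leaves}\label{s:leaves}

Let $W\subset\Sigma\setminus\{y,w\}$ be an essential open annulus, and $F$ a
properly embedded line in $W$ joining its two ends. A lift $\tilde F$
separates the preimage $\tilde W$ of $W$. Let $R$ be the open side
containing $T\tilde F$. We say that an element $\tilde f\in\GG(y,w)$
preserving $\tilde W$ \emph{advances} $F$ if
$\tilde f(R\cup\tilde F)\subset R$. Exchanging $y$ and $w$ replaces $T$ by
$T^{-1}$, and changes the sign of $\Lambda_\eta$.

\begin{prop}\label{p:positive}
Consider a maximal isotopy from the identity to $f$, and a leaf $F$ of a
transverse foliation. Let $y$ and $w$ be points in its two limit sets, and
$\tilde f\in\GG(y,w)$ the lift given by the isotopy. Then there is an
$\varepsilon>0$ such that
$$
|\Lambda_\eta(\tilde f;y,w)|\ge\varepsilon-4\eta
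$$
for all sufficiently small $\eta$.
\end{prop}
\begin{proof}
By Lemma~\ref{l:limit} the limit sets $C_1\ni y$ and $C_2\ni w$ are disjoint
continua, fixed by the isotopy. The component $W$ of
$\Sigma\setminus(C_1\cup C_2)$ containing $F$ is an invariant essential
annulus, and $F$ joins its ends. Every trajectory in $W$ is either
constant and disjoint from $F$, or homotopic in $W$ to a positively
transverse path. Exchanging $y$ and $w$ if necessary, we conclude that
$\tilde f$ advances $F$.

Choose a compact smooth essential annulus $W_0\subset W$, and a smooth
function on $\Sigma$ that is locally constant off $W_0$ and equals $0$ at $y$
and $1$ at $w$. Let $\tilde s$ be the lift of its Hamiltonian flow at time
$\varepsilon$. Only a compact part of $\tilde F$ lies above $W_0$, and
$\tilde f$ maps a neighbourhood of this part into $R$. So for small
$\varepsilon>0$ the map $\tilde h=\tilde f\tilde s^{-1}$ still advances $F$.
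By Example~\ref{ex:flux} we have $\Lambda_\eta(\tilde s)=\varepsilon$ for
small $\eta$. As the defect is at most $4\eta$, it suffices to show that
$\Lambda_\eta(\tilde h)\ge0$.

For $q\ge1$ put $\tilde g=\tilde h^qT$. This map has no fixed point in
$\tilde W$, because $\tilde h$ advances $F$. Outside $W$ we have $h=f$, and a
periodic trajectory is either constant or disjoint from the connected set
$C_1\cup F\cup C_2$. Its linking number is therefore zero. Thus $\tilde g$
has no fixed points at all.

Apply Theorem~\ref{t:foliation} to an isotopy fixing $y$ and $w$ that lifts
to end at $\tilde g$. Now the set $K$ is just $\{y,w\}$. By
Lemma~\ref{l:limit}, the closure of every leaf is an arc joining $y$ and
$w$. There are uncountably many leaves, so one of them, $F'$, has area zero.

The map $\tilde g$ advances $F'$ with respect to either $T$ or $T^{-1}$. To
decide which, take a recurrent point of $g$ in $W\setminus(F\cup F')$. When
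it returns close to itself at time $n$, its lift has been translated
approximately by some $T^k$. We have $k\ge n>0$, because $\tilde h$ advances
$F$. This rules out $T^{-1}$.

Choose a smooth disc $D$ of area $\eta$ containing the closure of $F'$ in its
interior. Each lift of $\partial D$ lies between two consecutive lifts of
$F'$, so $I(\tilde g,\partial D)$ contains no negative integer.
Proposition~\ref{p:Lambda}(1) gives
$$
q\Lambda_\eta(\tilde h)+c=\Lambda_\eta(\tilde g)\ge-\eta\ .
$$
Dividing by $q$ and letting $q\to\infty$ we obtain
$\Lambda_\eta(\tilde h)\ge0$.
\end{proof}

\begin{rem}\label{r:area}
The number $\varepsilon$ and the upper bound imposed on $\eta$ involve the
area form only on $W_0$ and near $y$ and $w$. They remain valid if $\omega$ is
replaced by a larger $f$-invariant area form that agrees with $\omega$ on
these sets. The annulus $W_0$ can be chosen to miss any given point.
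\end{rem}

\section{Distortion of Hamiltonian homeomorphisms}\label{s:dist}

We write $|\cdot|$ for the word length in a finitely generated group. The
letter $C$ stands for positive constants independent of $n$ and $m$.

\begin{thm}\label{t:sphere}
Let $f\neq\Id$ belong to a finitely generated group of area- and
orientation-preserving homeomorphisms of the sphere. If $f$ has at least
three fixed points, then $|f^n|\ge Cn$ for all $n\geq1$.
\end{thm}
\begin{proof}
There is an isotopy from the identity to $f$ fixing three points, and by
Theorem~\ref{t:foliation} we may take it to be maximal. Choose a leaf,
points $y$ and $w$ in its limit sets, and a third point $x\in K$. Put
$P=(x,y,w)$. The lift given by the isotopy is the preferred one. By
Propositions~\ref{p:positive} and~\ref{p:Lambda}(3) we can fix $\eta$ so
that $Q_\eta(f)\neq0$.

Cover the sphere by the interiors of finitely many smooth closed discs
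$B_i$ of area less than $\eta$. Fragmenting the generators, we write $f^n$ as
a product of at most $C|f^n|$ homeomorphisms, each supported in some $B_i$.
Since $Q_\eta(f^n)=nQ_\eta(f)$, it is enough to show that
\begin{equation}\label{e:word}
|Q_\eta(g)|\le C(m+1)
\end{equation}
whenever $g=g_m\cdots g_1\in G(P)$ and each $g_j$ is supported in some $B_i$.
Note that the factors $g_j$ need not fix $P$.

By compactness of $\Sigma^3$ there is a finite family $\DD$ of smooth closed
discs of area $\eta$, with pairwise transverse boundaries, such that any
three points together with any one $B_i$ lie in the interior of some member
of $\DD$. Fix $D_0\in\DD$ with $P$ in its interior. Put $h_0=\Id$ and
$h_j=g_j\cdots g_1$. For $1\le j\le m$ choose $D_j\in\DD$ whose interior
contains $h_{j-1}(P)$ and the support of $g_j$. Then $g_j(D_j)=D_j$, and the
interior of $D_j$ contains $h_j(P)$ too. Put $D_{m+1}=D_0$, and define
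$$
E_j=h_j^{-1}(D_j)\quad(0\le j\le m)\ ,\qquad E_{m+1}=g^{-1}(D_0)\ .
$$
The homeomorphism $h_j$ carries $(E_j,E_{j+1},P)$ to
$(D_j,D_{j+1},h_j(P))$.

The intersection of the interiors of two discs in $\DD$ has finitely many
components. Homeomorphisms supported in one component act transitively on
ordered tuples of distinct points in it. So there are only finitely many
such configurations up to homeomorphism. Hence the pairs $(E_j,E_{j+1})$
lie in a finite set of $G(P)$-orbits, independent of $g$. By the same
transitivity and Moser's theorem, each $E_j$ lies in the $G(P)$-orbit of
$D_0$. We can therefore represent the finitely many orbits by pairs
$(D_0,k_iD_0)$ with $k_i\in G(P)$. Induction on $j$ gives
$$
g^{-1}=\sigma_0k_{i_0}\sigma_1k_{i_1}\cdots\sigma_mk_{i_m}\sigma_{m+1}\ ,
$$
where every $\sigma_j\in G(P)$ preserves $D_0$. The quasimorphism $Q_\eta$
vanishes on the $\sigma_j$ by Proposition~\ref{p:Lambda}(4), and~\eqref{e:word}
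follows.
\end{proof}

Now let $S$ be closed of positive genus. We give it a metric of constant
curvature with area form $\omega$, and denote the universal cover by $\Pi$.
Put $d=2$ if $S$ is the torus, and $d=1$ otherwise. Each $f\in\Ham(S)$ has a
canonical lift $\hat f$ to $\Pi$, which commutes with the deck
transformations and, on the torus, has mean displacement zero. The map
$f\mapsto\hat f$ is a homomorphism.

If $g$ is supported in a small ball, then $\hat g$ is supported in the
disjoint lifts of that ball. A \emph{truncation} of $\hat g$ agrees with it
on finitely many of these lifts and is the identity elsewhere. For a
product of such maps $g$, we truncate each factor. By keeping enough lifts
we can make the truncated product agree with the lift of the product on any
given compact set. Truncations lie in the group $\KK$ of compactly
supported homeomorphisms of $\Pi$. Call an element of $\KK$
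\emph{$\eta$-small} if it is supported in finitely many disjoint closed
topological discs, each of area less than $\eta$. This property is
invariant under conjugation.

\begin{lem}\label{l:short}
Given $\eta$, the following holds for all sufficiently small $\delta$. Let
$\Phi=g_m\cdots g_1$, where each $g_j$ is a truncated lift of a
homeomorphism supported in a ball of radius $\delta$. If $\Phi$ fixes a
point $u$, then it is a product of at most $Cm^d$ elements that are
$\eta$-small and fix $u$.
\end{lem}
\begin{proof}
We use a system of short paths. For points $a,b$ at distance at most
$4\delta$, choose $\tau_{ab}\in\KK$ taking $a$ to $b$ and supported within
distance $\delta$ of the segment between them, with $\tau_{aa}=\Id$. For a
chain $\sigma$ of points with steps of length at most $4\delta$, let
$\tau_\sigma$ be the composition of these maps along $\sigma$.

Put $u_0=u$, $u_j=g_j\cdots g_1(u)$ and $\sigma_j=(u_0,\dots,u_j)$. The map
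$r_j=\tau_{u_{j-1}u_j}^{-1}g_j$ fixes $u_{j-1}$ and is supported in disjoint
balls of radius $2\delta$. We have
$$
\Phi=\tau_{\sigma_m}\cdot
\big(\tau_{\sigma_{m-1}}^{-1}r_m\tau_{\sigma_{m-1}}\big)\cdots
\big(\tau_{\sigma_0}^{-1}r_1\tau_{\sigma_0}\big)\ ,
$$
and each bracket is $\eta$-small and fixes $u$.

By the isoperimetric inequality of the hyperbolic or Euclidean plane, the
closed chain $\sigma_m$ can be reduced to a constant chain by at most $Cm^d$
moves. Each move replaces $(a,b)$ by $(a,a',b)$ or conversely, with all
three distances at most $4\delta$. It multiplies $\tau_\sigma$ by a conjugate
of $(\tau_{ab}^{-1}\tau_{a'b}\tau_{aa'})^{\pm1}$, which fixes $u$ and is
conjugate to a map supported in a ball of radius $5\delta$.
\end{proof}

\begin{thm}\label{t:genus}
Let $S$ be a closed surface of positive genus, and let $f\neq\Id$ belong to a
finitely generated subgroup of $\Ham(S)$. Then $|f^n|\ge Cn$ if the genus is
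at least two, and $|f^n|\ge C\sqrt n$ if $S$ is the torus.
\end{thm}
\begin{proof}
By~\cite{L2}, a Hamiltonian homeomorphism $f\neq\Id$ of $S$ has periodic
points of arbitrarily large period. Take one which is not fixed, and lift it
to $z\in\Pi$. If $z$ is not periodic for $\hat f$, then a power of $\hat f$
acts on it as a nontrivial deck transformation. In that case $\hat f^n(z)$
escapes at linear speed. The lifts of the generators have bounded
displacement, so $|f^n|\ge Cn$.

Suppose then that $z$ is periodic for $\hat f$. By~\cite{L3}, a non-fixed
periodic point of a homeomorphism of the plane has nonzero rotation number
modulo $1$ about some fixed point $o$. Replacing $f$ by a power, we may
assume that $\hat f$ fixes $z$ and $o$, and that these two points have
linking number $p$ with $|p|\ge2$. Here the linking number is the winding
number of one point about the other under a lifted isotopy. We treat the
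case $p\ge2$; the other is symmetric.

Fragment $f$, and let $g$ be a truncation of the lifted product. It is the
end of a compactly supported isotopy whose trajectories have diameters
bounded independently of the truncation. Hence there is an open ball $B$
about $o$, independent of the truncation, containing all fixed points of $g$
that have nonzero linking number with $o$. Fix a truncation $g$ whose
isotopy agrees with the lifted one on the trajectories of the points of
$B$.

We now work on the sphere $\Sigma=\Pi\cup\{\infty\}$, with an area form
agreeing with $\omega$ on a large ball. Adjust the isotopy of $g$ so that it
fixes $o$, and compose it with a negative full turn about $o$. This lowers
all linking numbers by one. Using Theorem~\ref{t:foliation}, replace it by a
maximal isotopy with $K\supset\{o,\infty\}$. The other points of $K$
originally had linking number one with $o$, so
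$K\setminus\{\infty\}\subset B$.

We claim that some leaf has both limit sets in $B$. Let $\Gamma$ and
$\Gamma'$ be transverse loops homotopic to the trajectories of $z$ and of a
point far outside the support of $g$. Normalise their winding functions to
vanish at $\infty$. Then $n_\Gamma(o)=p-1>0$, and $n_{\Gamma'}=-1$ on
$K\setminus\{\infty\}$. Choose a leaf entering a region where $n_\Gamma$ is
maximal. It stays there, so its $\omega$-limit set does not contain $\infty$.
Since $n_{\Gamma'}$ is nondecreasing along the leaf, it is at most $-1$ on
the $\alpha$-limit set, which therefore misses $\infty$ too. This proves the
claim.

Choose $y$ and $w$ in these limit sets. They are fixed by $\hat f$. For
elements of $\KK$ fixing $y$ and $w$, write $\Lambda_\eta$ for
$\Lambda_\eta(\,\cdot\,;y,w)$, computed with the lift that fixes the points
above $\infty$. Proposition~\ref{p:positive} gives $\varepsilon>0$ such that
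$|\Lambda_\eta(g)|\ge\varepsilon-4\eta$ for small $\eta$. Fix such an $\eta$,
smaller than $\varepsilon/16$ and than the area of $B$. By
Remark~\ref{r:area} the inequality persists when the area form is enlarged
near $\infty$. So in each of the following estimates we may assume that it
agrees with $\omega$ on a ball containing the supports of all the maps
involved, with area more than $\eta$ left outside.

Fragment the generators at the scale $\delta$ of Lemma~\ref{l:short}. Then
$f^n$ is a product of $m\le C|f^n|$ factors. Let $\Phi$ be a truncation of
the lifted product that agrees with $\hat f^n$ on $B$. Let $g_1$ be a
truncation of $\hat f$ such that $g_1=\hat f$ and $g_1^n=\hat f^n$ on $B$.
The maps $g^{-1}g_1$ and $\Phi^{-1}g_1^n$ are the identity on $B$, so
$\Lambda_\eta$ vanishes on them by Proposition~\ref{p:Lambda}(1). It follows
that
\begin{equation}\label{e:lower}
|\Lambda_\eta(\Phi)|\ge n|\Lambda_\eta(g_1)|-4\eta\ge
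n(\varepsilon-8\eta)-4\eta\ge\tfrac12n\varepsilon-4\eta\ .
\end{equation}

For an upper bound let $u$ be $y$ or $w$. For $\Psi\in\KK$ fixing $u$, put
$a_u(\Psi)=\Lambda_\eta(\tilde\Psi;\infty,u)$, where $\tilde\Psi$ is the lift
that is the identity near $\infty$. This is a quasimorphism of defect at
most $4\eta$. If $\Psi$ is $\eta$-small, there is a disc of area $\eta$
containing $u$ and $\infty$ whose boundary misses the support of $\Psi$, and
so $a_u(\Psi)=0$. Lemma~\ref{l:short} now gives $|a_u(\Phi)|\le Cm^d$.

The lifts used in $a_y(\Phi)$ and $a_w(\Phi)$ differ from the preferred ones
by the same power of the respective deck transformation $T$, given by the
linking number of $y$ and $w$. Thus Proposition~\ref{p:Lambda}(2) yields
$\Lambda_\eta(\Phi)=a_w(\Phi)-a_y(\Phi)$. Comparing with~\eqref{e:lower} we
obtain $n\le C|f^n|^d$. Finally, such a bound for a power of the original
map implies one for the map itself.
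\end{proof}

\section{Actions of lattices on surfaces}\label{s:lattices}

Let $\Gamma$ be an irreducible non-uniform lattice in a connected semisimple
Lie group with finite centre, without compact factors, and of real rank at
least two. The subgroups of finite index in $\SL_n(\Z)$, $n\ge3$, are
examples. We use the following facts, which apply equally to the subgroups
of finite index in $\Gamma$.
\begin{enumerate}
\item Every infinite normal subgroup has finite index, and the
abelianisation is finite~\cite{M}.
\item Every homomorphism to the mapping class group of a closed surface has
finite image~\cite{FM}.
\item The group $\Gamma$ is finitely generated and contains unipotent
elements $u$ of infinite order. These satisfy $|u^n|=O(\log n)$~\cite{LMR}.
\item By~\cite{CLM}, $\Gamma$ contains an irreducible non-uniform lattice of
$\SL_3(\R)$, of $\SL_3(\C)$, or of a product of at least two copies of
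$\SL_2(\R)$ and $\SL_2(\C)$. In the first two cases it therefore contains an
integral Heisenberg group. In the last case it contains a subgroup of finite
index in $\SL_2(\mathcal O)$, for a ring of algebraic integers $\mathcal O$
with infinitely many units.
\end{enumerate}

\begin{thm}\label{t:zimmer}
Every action of $\Gamma$ on a compact surface by area-preserving
homeomorphisms factors through a finite group. The surface may be
non-orientable and may have boundary, and the action need not preserve an
orientation.
\end{thm}
\begin{proof}
Doubling along the boundary, passing to the orientation cover, and passing
to a subgroup of finite index, we may assume that the surface $S$ is closed
and oriented and that the action $\rho$ preserves the orientation. By (1) it
suffices to show that $\rho$ has infinite kernel.

Suppose that $S$ has positive genus. By (2) and (1), a subgroup of finite
index acts by homeomorphisms that are isotopic to the identity and have
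zero mass flow, that is, through $\Ham(S)$. It contains an element $u$ as in
(3), and Theorem~\ref{t:genus} forces $\rho(u)=\Id$.

Now let $S$ be the sphere. By (4) there is a solvable subgroup
$R\subset\Gamma$ with a nontrivial torsion-free abelian normal subgroup $N$
having two properties: $|u^n|=o(n)$ for all $u\in N$, and
$N\cap[R',R']\neq1$ for every subgroup $R'$ of finite index in $R$. For the
Heisenberg group, $N$ is the centre. In $\SL_2(\mathcal O)$, we let $N$
consist of the upper triangular unipotent matrices in the given subgroup,
and adjoin a diagonal matrix of infinite order to obtain $R$.

Assume that $\rho$ is injective on $N$. By Theorem~\ref{t:sphere}, for
$1\neq u\in N$ no positive power of $\rho(u)$ has three fixed points. On the
other hand, $\rho(u)$ has at least two, by the Lefschetz theorem and
Brouwer's plane translation theorem. So $\rho(u)$ has exactly two periodic
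points $y$ and $w$. Every element of $N$ preserves this pair, so the pair is
the same for all $u\neq1$. Hence $R$ preserves it, and a subgroup $R'$ of
index at most two fixes both points.

The preimage of $\rho(R')$ in $\GG(y,w)$ is solvable, so each $\Lambda_\eta$
is a homomorphism on it. Choose $1\neq u\in N\cap[R',R']$. Then $\rho(u)$ has
a lift $\tilde f$ in the commutator subgroup of this preimage, and
$\Lambda_\eta(\tilde f)=0$ for all $\eta$. Apply Theorem~\ref{t:foliation} to
an isotopy fixing $y$ and $w$ that gives this lift. We have $K=\{y,w\}$, so
any leaf has $y$ and $w$ as its limit sets. This contradicts
Proposition~\ref{p:positive}. Thus $\rho$ is not injective on $N$, and its
kernel is infinite.
\end{proof}

\begin{rem}
By the Oxtoby--Ulam theorem~\cite{OU}, area can be replaced in
Theorem~\ref{t:zimmer} by any finite measure of full support that has no
atoms and vanishes on the boundary.
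\end{rem}

\begin{rem}
Cocompact lattices have no distorted elements of infinite order, and our
argument does not apply to them. We also do not know whether the bound
$\sqrt n$ in Theorem~\ref{t:genus} can be improved to a linear one.
\end{rem}

\section*{Appendix:\\ A one-sided bound for the spectral norm}

We prove Proposition~\ref{p:norm}. It refines the bounds of Kislev and
Shelukhin~\cite{KS} and of Shelukhin~\cite{Sh}, and shares their strategy of
finding an operation that relates the point class to the fundamental class.
The operation we use is modelled on the basepoint action of Heegaard Floer
theory~\cite{Sa}.

\begin{proof}[Proof of Proposition~\ref{p:norm}]
We may replace $B$ by a slightly smaller closed disc, and pass to the limit
at the end. By (S2) we may perturb $H$ away from $B$ so that the time-one
image of $L$ is transverse to $L$. No chord meets $B$, because the points
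of $B$ are stationary. Choose a regular time-dependent complex structure
that is independent of time over $B$. This is possible because the ends of
every Floer strip lie outside $B$. Fix a point $x$ in the interior of $B$.

The group $\pi_2(S^2,L)$ is freely generated by the two hemispheres. The
Floer complex generated by chords with homotopy classes of cappings is
therefore a finitely generated free module over
$\F_2[s^{\pm1},t^{\pm1}]$, where $s$ denotes recapping by the hemisphere
containing $x$, and $t$ recapping by the other. The PSS map is a chain
homotopy equivalence from the pearl complex of $L$ to this
complex~\cite{BC,Za}. For a Morse function on $L$ with two critical points,
the pearl complex has generators $p$ and $e$, with
$$
\partial p=(s+t)e\ ,\qquad\partial e=0\ .
$$
Setting $s=t$ gives the complexes that define the spectral invariants. In
these, $p$ and $e$ represent the point class and the fundamental class, and
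multiplication by $t$ lowers the action by $A$.

As a basis of the Floer complex choose one capping of each chord, with
multiplicity zero at $x$. For a matrix $M$ over $\F_2[s^{\pm1},t^{\pm1}]$,
let $M'$ be obtained by applying the derivation $s\,\partial/\partial s$ to
its entries. Differentiating $\partial^2=0$ shows that $\partial'$ is a chain
map. If $\Theta$ is the matrix of the PSS map, differentiating
$\partial\Theta=\Theta\partial$ shows that $\partial'\Theta$ and
$\Theta\partial'$ are chain homotopic. Now set $s=t$. In the pearl complex
$\partial'p=te$. Hence, in the Floer complex, $\partial'$ maps any cycle
representing the point class to one representing $t$ times the fundamental
class.

By our choice of basis, the exponent of $s$ in the contribution of a Floer
strip to $\partial$ is its intersection number with $x$. The strip
contributes to $\partial'$ only if this number is odd. Over the interior of
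$B$ the strip is a proper holomorphic map, so it then covers the interior of
$B$, and its energy is at least $\area(B)$. Thus $\partial'$ lowers the
action by at least $\area(B)$, and
$$
\ell_+(H)-A\le\ell_-(H)-\area(B)\ .\qedhere
$$
\end{proof}

\end{document}
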